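\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\renewcommand\theenumi{\alph{enumi}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\qu}{/\kern-.7ex/}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\Hom}{Hom}
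\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title[Quantum Kirwan morphism in all genera]{Quantum Kirwan morphism and Gromov-Witten invariants of quotients in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a connected reductive group $G$ act on a smooth polarized projective variety $X$, with finite stabilizers on the semistable locus. Woodward's quantum Kirwan map relates the genus zero theories of $X$ and $X\qu G$. We extend it to all genera under the same hypotheses. The source of the extension is the Gromov-Witten theory of a smooth projective approximation to the homotopy quotient, independent of the polarization. We prove that a twisted theory of the orbifold $X\qu G$ is a direct summand of the source, up to an $R$-matrix computed in genus zero. This gives a finite graph sum for the Gromov-Witten classes of $X\qu G$ in every genus, twisted sectors included. Semisimplicity and positivity are not assumed.
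\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a connected complex reductive group $G$ act on a smooth polarized projective variety $X$. Suppose that the semistable locus is non-empty and has finite stabilizers, and write $Y=X\qu G$ for the quotient stack. Woodward \cite{qk1,qk3} constructed a quantum Kirwan map
$$\kappa_X^G:QH_G(X)\to QH(Y)[[\zeta]].$$
He proved that at $\zeta=0$ it is a morphism of the genus zero parts of the two cohomological field theories (CohFTs), and that it intertwines the gauged potential of $X$ with the graph potential of $Y$. The restriction to genus zero is pointed out in \cite[Section 2]{qk1}: the moduli spaces that define such morphisms have no counterpart there in higher genus. In this paper we remove the restriction.

Gluing in higher genus uses the inverse of the Poincar\'e pairing, and the pairing on $H_G(X)$ takes values in $H(BG)$. We therefore replace the homotopy quotient by a compact approximation. Embed $G$ in a product $G'\subset GL(r)$ of general linear groups, and put
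$$V=V_0\oplus V_1,\qquad V_0=\Hom(\C^N,\C^r\oplus{\det}^{-1}),\qquad V_1=\Hom(\C^N,\C).$$
Let $V^\circ\subset V$ consist of the maps that are surjective onto each block of $\C^r$ and onto each of the two lines. The varieties $X\times_GV^\circ$ approximate the homotopy quotient as $N\to\infty$ \cite{totaro}. A group $S=\C^\times$, with equivariant parameter $\varphi$, acts with weight $1$ on $V_0$ and with a positive weight $k$, chosen later, on $V_1$.

We write $\Omega^{M,\bt}$ for the CohFT of a target $M$, with a descendant class $\bt$, the \emph{background}, inserted at any number of additional markings. A \emph{morphism} of CohFTs is the projection to a direct summand after the action of an $R$-matrix (Definition \ref{morphism}). In genus zero it gives a homomorphism of quantum products. The theory $\Omega^{Y,V,\bt}$ is that of $Y$ twisted by the inverse $S$-equivariant Euler class of the index of $V$. Put $e_V=k^N\varphi^{\dim V}$, and let $\age$ denote the age of $V$ on each twisted sector of $Y$. Our Novikov field has some additional variables. The \emph{specialization} $\spe$ discards the monomials whose degrees do not come from $X/G$ and then lets $\varphi\to\infty$.

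\begin{theorem}[Quantum Kirwan morphism in all genera]\label{main}
For $N$ sufficiently large there is a smooth projective $S$-equivariant compactification $X_N$ of $X\times_GV^\circ$ such that the following hold for every polarization of $X$ as above and every formal even class $\alpha\in H_G(X)$.
\begin{enumerate}
\item {\rm (Morphism)} There are backgrounds $\bt_N,\bt_Y$ and a morphism of CohFTs in all genera
$$K(\zeta):\Omega^{X_N,\bt_N}\longrightarrow\Omega^{Y,V,\bt_Y}.$$
The backgrounds and $K$ are given by the genus zero formulas \eqref{data}.
\item {\rm (Genus zero)} We have $\spe(\varphi^{\age}\bt_Y)=\kappa_X^G(\alpha)$, and $K$ specializes to the linearization of $\kappa_X^G$ in the sense of \eqref{linear}.
\item {\rm (Classes of the quotient)} Let $\rho$ be the completion \eqref{kato} of $K$. For $n\ge1$, $2g-2+n>0$ and any orbifold cohomology classes $\gamma_1,\ldots,\gamma_n$ of $Y$,
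$$\Omega^{Y,\kappa_X^G(\alpha)}_{g,n}(\gamma_1,\ldots,\gamma_n)
=\spe\Big(e_V^{1-g}\big((\rho^{-1})^*\Omega^{X_N,\bt_N}\big)_{g,n}(\varphi^{-\age}\gamma_1,\ldots,\varphi^{-\age}\gamma_n)\Big).$$
The left side is untwisted. The right side is a finite sum over stable graphs, with Gromov-Witten classes of $X_N$ at the vertices.
\end{enumerate}
\end{theorem}

\begin{example} {\rm (Torus actions)} If $G$ is a torus, we may take $X_N$ to be an $X$-bundle over a smooth projective toric variety that depends only on $G$ and $N$. This single bundle then computes the Gromov-Witten classes of all the orbifold quotients of $X$.
\end{example}

More generally, $X_N$ is an $X$-bundle if $G$ is a product of general linear groups and the action is abundant (Definition \ref{abundant}). In the remaining cases the boundary of $X_N$ involves a resolution of singularities, and we do not claim a canonical choice.

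In genus zero, the relation between the theories of $X$ and $Y$ has been developed further by Pomerleano-Teleman \cite{pt}, Iritani \cite{blowup,fourier}, Gu-Yu-Yu \cite{gyy} and Gonz\'alez \cite{gonzalez}. In higher genus, Ciocan-Fontanine-Kim \cite{cfk} and Zhou \cite{zhou} compare stable maps with quasimaps for quotients of affine varieties; there both sides depend on the polarization. Iritani \cite{toric} decomposes the all-genus theory under toric birational transformations, using semisimplicity.

The proof realizes $X_N$, and an orbifold having $Y$ as an $S$-fixed component, as two quotients of one variety. Woodward's localized adiabatic limit theorem shows that the two theories agree on their common fixed components. An argument with Seidel's operator shows that these components are enough. We borrow several ideas. The use of the grading to compare Novikov completions is from Iritani \cite{blowup}. Polynomiality in an equivariant parameter was used to reconstruct higher genus invariants by Fan-Lee \cite{fanlee} and Fan \cite{fan}. Closest in method is \cite{openai}, where a shift operator transports Virasoro constraints between the two fixed components of $\P(E\oplus\cO)$.

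\section{Morphisms of cohomological field theories}

\subsection{Pull-backs and morphisms}

Let $R$ be a commutative $\Q$-algebra. A \emph{state space} is a finitely generated projective $\mathbb{Z}/2$-graded $R$-module $\cH$ with a perfect even supersymmetric pairing. The inverse of the pairing is denoted $\Delta\in\cH\otimes\cH$, and Koszul signs are suppressed. A CohFT is a collection of symmetric maps
$$\Omega_{g,n}:\cH^{\otimes n}\to H(\Mbar_{g,n})\otimes R,\qquad n\ge1,\quad 2g-2+n>0,$$
satisfying the two gluing axioms. We impose no unit axiom. For an even series $K\in\Hom(\cH,\cH')[[\zeta]]$, let $K^\dagger(\zeta)$ be the adjoint of $K(-\zeta)$. The series is \emph{unitary} if $K^\dagger$ is its inverse.

\begin{definition} {\rm (Pull-back)}
Let $\rho\in\Hom(\cH,\cH')[[\zeta]]$ be unitary and let $\Omega'$ be a CohFT on $\cH'$. Then $(\rho^*\Omega')_{g,n}(v_1,\ldots,v_n)$ is the sum over stable graphs $\Gamma$, with weights $1/|\Aut\Gamma|$, of the push-forwards of the classes obtained by placing $\Omega'$ at each vertex, $\rho(-\psi_i)v_i$ at the $i$-th leg, and at each edge
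$$\frac{\Delta'-(\rho(-\psi)\otimes\rho(-\psi'))\Delta}{\psi+\psi'}.$$
\end{definition}

This is Givental's $R$-matrix action combined with the isometry $\rho(0)$. The result is a CohFT, and $(\rho_2\rho_1)^*=\rho_1^*\rho_2^*$ \cite[Section 2]{ppz}. Since stable graphs are connected, pull-back commutes with direct sums.

\begin{definition}\label{morphism} {\rm (Morphisms)}
Suppose that $K\in\Hom(\cH,\cH')[[\zeta]]$ satisfies $KK^\dagger=1$. A \emph{completion} of $K$ is a unitary series $\rho=(K,K'')$ from $\cH$ to an orthogonal sum $\cH'\oplus\cH''$. We call $K$ a \emph{morphism} from $\Omega$ to $\Omega'$ if $\Omega=\rho^*(\Omega'\oplus\Omega'')$ for some completion $\rho$ and some CohFT $\Omega''$.
\end{definition}

Morphisms can be composed. The case $(g,n)=(0,3)$ shows that $K(0)$ is a homomorphism for the products defined by the three-point functions.

Completions always exist. Put $P=K^\dagger K$ and $P_0=P(0)$. These are idempotents fixed by $\dagger$, and $(P-P_0)^2$ commutes with both. The usual formula for conjugating nearby projections,
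$$U=\big(P_0P+(1-P_0)(1-P)\big)\big(1-(P-P_0)^2\big)^{-1/2},$$
defines a unitary series with $UP=P_0U$. Hence
\begin{equation}\label{kato}
\rho=(K,(1-P_0)U),\qquad \cH''=\ker P_0
\end{equation}
is a completion.

\begin{lemma}\label{criterion} Suppose that $KK^\dagger=1$.
\begin{enumerate}
\item {\rm (Criterion)} Let $\rho$ be any completion. Then $K$ is a morphism if and only if
$$((\rho^{-1})^*\Omega)_{g,n}(v,u_2,\ldots,u_n)=\Omega'_{g,n}(v,u_2',\ldots,u_n')$$
for all $v\in\cH'$ and $u_i=(u_i',u_i'')\in\cH'\oplus\cH''$.
\item {\rm (Change of rings)} Morphisms are preserved by base change. If $K,\Omega,\Omega'$ are defined over $R$, and $K$ is a morphism over a ring containing $R$, then it is a morphism over $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equations in (a) say that $(\rho^{-1})^*\Omega$ is the direct sum of $\Omega'$ and its own restriction to $\cH''$. Two completions differ by a unitary series acting on the second summand, so this condition is independent of $\rho$. Part (b) follows from (a) applied to \eqref{kato}.
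\end{proof}

\subsection{Cancellation}

\begin{lemma}\label{cancel} {\rm (Cancellation)}
Let $\Omega^1,\Omega^2$ be CohFTs over $R$ on $\cH_1,\cH_2$, and let $K\in\Hom(\cH_1,\cH_2)[[\zeta]]$ satisfy $KK^\dagger=1$. Suppose that $\pi:\Omega^2\to\Omega^3$ and $\pi K:\Omega^1\to\Omega^3$ are morphisms over a ring $R'\supset R$. If $\pi(0)$ is injective on the $R$-module $\cH_2$, then $K$ is a morphism.
\end{lemma}

\begin{proof}
After pulling back $\Omega^1$ by the inverse of a completion, we may assume that $K$ is the projection $\cH_1=\cH_2\oplus\cH''\to\cH_2$. We show by induction on $3g-3+n$ that $\Omega^1$ equals the collection of tensors $\Theta=\Omega^2\oplus\Omega^1|_{\cH''}$. Put $\delta=\Omega^1_{g,n}-\Theta_{g,n}$.

Let $\rho$ be a completion of $\pi$. Then $\hat\rho=\rho\oplus1$ is a completion of $\pi K$. By Lemma \ref{criterion}, the graph sums
$$(\hat\rho^{-1})^*\Omega^1\qquad\text{and}\qquad(\hat\rho^{-1})^*\Theta=(\rho^{-1})^*\Omega^2\oplus\Omega^1|_{\cH''}$$
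agree when the first input $v$ lies in the state space of $\Omega^3$. Graphs with an edge contribute equally to both, by induction. Since the operators on the other legs are invertible, we obtain
$$\delta(\pi^\dagger(-\psi_1)v,u_2,\ldots,u_n)=0\qquad\text{for all }u_i\in\cH_1.$$
Fix the $u_i$, and write $\delta(u,u_2,\ldots,u_n)=(u,\eta)$ for $u\in\cH_2$, where $\eta\in\cH_2\otimes H(\Mbar_{g,n})$. Then $\pi(\psi_1)\eta=0$. The part of $\eta$ of lowest degree on $\Mbar_{g,n}$ is killed by $\pi(0)$, so $\eta=0$. By symmetry $\delta$ vanishes whenever some input lies in $\cH_2$. It vanishes by definition when all inputs lie in $\cH''$.
\end{proof}

\section{Equivariant Gromov-Witten theory and localization}

\subsection{Gromov-Witten classes with a background}

In this section and the next, $G$ is any connected reductive group and $Z$ is a smooth projective $G\times S$-variety. Degrees $d$ lie in the dual $N_1^G(Z)$ of the subspace of $H^2_G(Z,\Q)$ spanned by linearized line bundles. We allow polarizations $\omega$ to be real ample classes. A polarization is \emph{regular} if its semistable locus is non-empty and has finite stabilizers. This is an open condition, and on it the semistable locus is locally constant \cite{dh}. A regular polarization is \emph{generic} if $\omega:N_1^G(Z)\to\R$ is injective.

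\begin{definition} {\rm (Coefficient rings)}
The rings $\Lambda_\omega\subset\cA_\omega\subset\cB_\omega$ consist of the series $\sum c_dq^d$ having finitely many terms with $\omega(d)$ below any given bound, and with $c_d$ in $\Q$, $\Q[\varphi]$ and $\Q[\varphi^{\pm1}]$ respectively. We also adjoin finitely many formal variables $x=(x_i)$. A series is \emph{small} if each of its monomials $q^dx^m$ has $\omega(d)>0$, or $d=0$ and $m\ne0$.
\end{definition}

Let $M=Z\qu G$ for a regular polarization. Its state space $\cH(M)$ is the $S$-equivariant cohomology of the rigidified inertia stack, which is free over $\Q[\varphi]$. We use the orbifold pairing of \cite{agv} and the cotangent classes of the coarse curves, so that the splitting axiom has the same form as for varieties. If $F$ is a union of components of $M^S$, the theory of $F$ will always be twisted by the inverse Euler class of the index of its normal bundle. Thus restriction $\cH(M)\to\cH(M^S)$ is an isometry over $\Q[\varphi^{\pm1}]$.

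\begin{definition} {\rm (Backgrounds)}
A \emph{background} on $M$ is a small series $\bt(\zeta)$ in $q,x$ with even coefficients in $\cH(M)[\zeta]$. On $F$ we allow coefficients in $\cH(F)[[\zeta]]$, since there the cotangent classes are nilpotent. Put
$$\Omega^{M,\bt}_{g,n}(v_1,\ldots,v_n)=\sum_{m,d}\frac{q^d}{m!}\,f_*\Big([\Mbar_{g,n+m}(M,d)]^{\rm vir}\cap\prod_{i\le n}\mathrm{ev}_i^*v_i\prod_{i>n}\mathrm{ev}_i^*\bt(-\psi_i)\Big),$$
where $f$ is the forgetful map to $\Mbar_{g,n}$.
\end{definition}

By the splitting axiom this is a CohFT over $\cA_\omega[[x]]$, or over $\cB_\omega[[x]]$ in the case of $F$. Let $\lla\ \rra$ denote genus zero descendant correlators with the same background, and write $\Delta=\sum\phi_a\otimes\phi^a$. Define
\begin{align*}
J(\bt)&=\zeta+\bt(\zeta)+\sum\lla\tfrac{\phi_a}{\zeta-\psi}\rra\phi^a,\\
DJ(u)&=u(\zeta)+\sum\lla u(-\psi),\tfrac{\phi_a}{\zeta-\psi}\rra\phi^a,\\
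W&=\sum\lla\tfrac{\phi_a}{\zeta-\psi},\tfrac{\phi_b}{\zeta'-\psi}\rra\phi^a\otimes\phi^b.
\end{align*}
Let $L(\zeta)$ be the restriction of $DJ$ to inputs independent of $\zeta$. The coefficient of each $q^dx^m$ in these series is a rational function of $\zeta$, and $[\ ]_+$ will denote the non-negative part of a Laurent expansion. We use the following standard consequences of the splitting axiom and the topological recursion relations \cite{km,givental,cone,tseng}. In them $1/(\zeta-\psi)$ is expanded in powers of $\psi$.

\begin{proposition}\label{standard}
The following hold for $M$ and for $F$.
\begin{enumerate}
\item {\rm (Unitarity)} $L^\dagger L=1$ and $(\zeta+\zeta')W=(L(\zeta)\otimes L(\zeta')-1)\Delta$.
\item {\rm (Tangent spaces)} $DJ(u)=L[L^{-1}u]_+$.
\item {\rm (Ancestors)} In $\Omega_{g,n}$, a descendant input $u(-\psi)$ may be replaced by $[L^{-1}u]_+(-\bar\psi)$, where $\bar\psi$ is pulled back from $\Mbar_{g,n}$.
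\item {\rm (Differential equation)} For $\partial=\partial/\partial x_i$ we have $\zeta\partial L=LA$, where $A$ is the self-adjoint operator defined by $(Au,v)=\lla u,v,\partial\bt(-\psi)\rra$.
\end{enumerate}
\end{proposition}

\subsection{The localization morphism}

The next result is due to Givental \cite{givental} for isolated fixed points and orbits. Other cases are treated in \cite{zong,cgt,openai}. We need arbitrary fixed loci in orbifolds, so we give the argument. Restrictions to $M^S$ are expanded at $\zeta=0$.

\begin{proposition}\label{loc} {\rm (Localization morphism)}
Let $F=M^S$ and let $\bt$ be a background on $M$. Give $F$ the background $\bt_F=[J_M(\bt)|_F]_+-\zeta$, and put $\pi(v)=L_F^{-1}(L_Mv|_F)$. Then $\pi$ is a unitary power series in $\zeta$ over $\cB_\omega[[x]]$, and
$$\Omega^{M,\bt}=\pi^*\Omega^{F,\bt_F}.$$
\end{proposition}

\begin{proof}
We use virtual localization \cite{gp}. A finite cover of $S$ acts on the domain of a fixed stable map. Call an irreducible component \emph{moving} if the action on it is non-trivial. Such a component is rational, it has at most two special points, and the tangent weights at these points are non-zero. A \emph{cluster} is a connected component of the union of the other components. It is a stable map to $F$.

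At a node joining a cluster to a moving component, $\psi+\psi'$ has non-zero weight. Such a node therefore persists in the fixed locus. By the splitting axiom, the localization contribution factors when we cut at such nodes. Each node contributes $\Delta/(-\psi-\psi')$, and a cluster contributes the twisted virtual class of $F$. We apply this rule first in genus zero.

Let $\bt_F$ denote, for the moment, $\bt|_F$ plus the contributions to $J_M|_F$ in which the distinguished marking is on a moving component. Define $\ell(v)$ in the same way from $L_Mv|_F$, with first term $v|_F$. Let $E$ be the contribution to $W_M|_{F\times F}$ in which both distinguished markings are on moving components. All three are power series, because the relevant classes $\psi$ have non-zero weight. Cutting out the clusters that contain a distinguished marking gives
$$J_M|_F=J_F(\bt_F),\qquad L_Mv|_F=DJ_F(\ell(v)),\qquad W_M|_{F\times F}=W_F+(DJ_F\otimes DJ_F)E.$$
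Here $W_F$ accounts for two markings on the same cluster. The first equation shows that the two definitions of $\bt_F$ agree. By Proposition \ref{standard} (a), (b), the other two give
\begin{equation}\label{legedge}
[L_F^{-1}\ell(v)]_+=\pi(v),\qquad
[(L_F^{-1}\otimes L_F^{-1})E]_+=\frac{(\pi(\zeta)\otimes\pi(\zeta'))\Delta_M-\Delta_F}{\zeta+\zeta'}.
\end{equation}
In particular $\pi$ is a power series. It is unitary because $L_M$ and $L_F$ are.

Now consider a fixed map contributing to $\Omega^{M,\bt}_{g,n}$. The forgetful map $f$ contracts every moving component. Cut out the clusters that $f$ does not contract to points. They form the vertices of a stable graph. Each remaining piece is a rational tree, attached along moving components, of one of three kinds:
\begin{itemize}
\item It is attached once and has none of the first $n$ markings. These trees, with the background markings on the cluster, sum to $\bt_F$.
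\item It is attached once and has the $i$-th marking, $i\le n$. These trees, with the case that the marking is on the cluster, sum to the descendant input $\ell(v_i)$.
\item It is attached twice and has none of the first $n$ markings. These trees sum to the descendant input $E$.
\end{itemize}
Proposition \ref{standard} (c) and \eqref{legedge} convert this graph sum into $\pi^*\Omega^{F,\bt_F}$.
\end{proof}

Consequently, for any union $F$ of components of $M^S$, the corresponding component $\pi_F$ of $\pi$ is a morphism $\Omega^{M,\bt}\to\Omega^{F,\bt_F}$.

\subsection{Injectivity}

The \emph{weight} $w(C)$ of a fixed component $C$ is the sum of the weights of $S$ on its normal bundle. The proof of the next result uses Seidel's operator \cite{seidel} in the three-point form of \cite{lmp}; compare McDuff's use of its leading term in \cite{mcduff}.

\begin{proposition}\label{inj} {\rm (Injectivity)}
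Suppose that $\omega$ is generic, and let $F$ be the union of the fixed components of weight at most zero. Then $\pi_F(0)$ is injective on $\cH(M)\otimes_{\Q[\varphi]}\cA_\omega[[x]]$.
\end{proposition}

\begin{proof}
By considering terms of lowest order we may set $x=0$. We replace $S$ by a cover that acts trivially on the stack $M^S$, which only rescales $\varphi$. Write $\pi_0=\pi(0)$.

Let $\mathcal{E}=M\times_S(\C^2-\{0\})\to\P^1$, with the fiberwise action of $S$. It is again a quotient of the kind we consider. Its fixed locus is $M^S\times\P^1$, and a normal summand $N_j$ of weight $j$ extends to $N_j\boxtimes\cO(j)$. Equivariant classes on $M$, and in particular the background, extend to $\mathcal{E}$. We define degrees by choosing $S$-linearizations of line bundles, and record the degree over $\P^1$ by a further Novikov variable $y$. Let $hu$ denote the push-forward of a class $u$ from a fiber.

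Curves that contribute modulo $y$ lie in fibers. So modulo $y$ a genus zero invariant with one input $hu$ is the corresponding invariant of the fiber, and an invariant with two such inputs vanishes. The same holds for $M^S\times\P^1$. It follows that $\pi^{\mathcal{E}}(hu)=h\pi(u)$ modulo $y$.

Define an endomorphism $\Sigma$ of $\cH(M)\otimes\cA_\omega$ by letting $(\Sigma u,v)$ be the coefficient of $y$ in $\Omega^{\mathcal{E}}_{0,3}(hu,hv,h1)$. Apply Proposition \ref{loc} to $\mathcal{E}$ with $(g,n)=(0,3)$. A term in which the factor $y$ comes from $\pi^{\mathcal{E}}$ or from the background still has two inputs supported on fibers, so it vanishes. Hence
$$\pi_0\Sigma=\Big(\bigoplus_C\Sigma_C\Big)\pi_0,$$
where $(\Sigma_Cu,v)$ counts sections of $C\times\P^1$ with inputs $hu$, $hv$, $h\pi_0(1)$, the background being taken modulo $y$. The constant sections, of degree $d_C$ say, give the leading term. For these, the index of $N_j\boxtimes\cO(j)$ exceeds that of $N_j$ by $j$ copies of $N_j$. Since $\pi_0(1)-1$ is small,
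$$\Sigma_C=q^{d_C}\Big(\prod_j\Eul_S(N_j)^{-j}+\text{small}\Big).$$
Extend the valuation $\min\omega(d)$ from $\cB_\omega$ to an algebraic closure of its fraction field. Then every eigenvalue of $\Sigma_C$ has the form
\begin{equation}\label{eigen}
c\,\varphi^{-w(C)}q^{d_C}(1+\epsilon),\qquad c\in\Q^\times,
\end{equation}
with $\epsilon$ of positive valuation.

Since $\omega$ is generic, $\Lambda_\omega$ is a complete valued field. The ring $\cA_\omega$ is its Tate algebra in one variable, and so is a principal ideal domain \cite[Section 5.2]{bgr}. The kernel $\mathcal{N}$ of $\pi_F(0)$ on $\cH(M)\otimes\cA_\omega$ is therefore free. It is preserved by $\Sigma$, so $\det(\Sigma|_{\mathcal{N}})\in\cA_\omega$. On the other hand, over the fraction field of $\cB_\omega$ the isomorphism $\pi_0$ embeds the span of $\mathcal{N}$ in the sum of the $\cH(C)$ with $w(C)>0$. If $\mathcal{N}\neq0$, then \eqref{eigen} shows that the leading coefficient of $\det(\Sigma|_{\mathcal{N}})$ is a non-zero multiple of a negative power of $\varphi$. This is a contradiction.
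\end{proof}

\section{Comparison of two quotients}

\subsection{Localized gauged potentials}

Let $\alpha=\sum x_i\alpha_i$, with homogeneous even classes $\alpha_i\in H_{G\times S}(Z)$. We recall the localized gauged potential of \cite[Section 9.3]{qk3}. Consider maps to the stack $Z/G$ from a parametrized line, with a possible orbifold point at $\infty$ that maps to $M$. A stable map to a fiber $Z$, carrying the markings, may be attached at $0$. On the locus fixed by rotation of the line, insert $\alpha$ at the markings and divide by the Euler class of the virtual normal complex. Then push forward by evaluation at $\infty$, and sum over degrees and numbers of markings. We denote the result by $I(\alpha)$. It is normalized to begin with $\zeta$, the rotation parameter.

\begin{theorem}\label{woodward} {\rm (Localized adiabatic limit theorem, \cite[Theorem 1.6]{qk1}, \cite[Section 9.4]{qk3})}
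For a regular polarization, the quantum Kirwan map $\kappa(\alpha)$ is a background on $M$ whose degree zero term is the classical Kirwan image of $\alpha$, and
$$I(\alpha)=J_M(\kappa(\alpha)).$$
\end{theorem}

The finiteness of the set of degrees of bounded energy is also proved in \cite{gsw}. It passes from rational to real polarizations by taking convex combinations within a chamber. The $S$-equivariant statement follows from the non-equivariant one: apply it to $Z\times_S(\C^{m+1}-\{0\})$, keep the classes of degree zero on $\P^m$, and let $m\to\infty$.

Two properties are immediate from the definition of $I$.
\begin{enumerate}
\item {\rm (Locality)} The restriction of $I$ to an open substack $U\subset M$ depends only on $U\subset Z/G$, and not on the polarization. Indeed the same is true of the moduli stack lying over $U$ and of its obstruction theory.
\item {\rm (Homogeneity)} By the formula for the virtual dimension, $I$ is homogeneous for the age grading, where
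$$\deg q^d=(c_1^G(Z),d),\qquad \deg\zeta=\deg\varphi=1,\qquad \deg x_i=1-\deg_\C\alpha_i.$$
Hence so are $\kappa(\alpha)$ and all the series built from it.
\end{enumerate}

\begin{definition} {\rm (Linearized quantum Kirwan map)}
For $\beta\in H_{G\times S}(Z)$ put
$$\sk(\beta)=L^{-1}\partial_\beta I(\alpha)=[L^{-1}D_\alpha\kappa(\beta)]_+\in\cH(M)\otimes\cA_\omega[[x,\zeta]].$$
\end{definition}

By Proposition \ref{standard} (c), $\sk(\beta)$ is the ancestor form of the descendant input $D_\alpha\kappa(\beta)$. Modulo small terms it is the classical Kirwan image of $\beta$.

\subsection{The comparison theorem}

Let $\omega_\pm$ be regular polarizations. The quotients $M_\pm$ are open substacks of $Z/G$. We give them the backgrounds $\kappa_\pm(\alpha)$, and mark all associated objects with $\pm$.

\begin{theorem}\label{compare} {\rm (Comparison of quotients)}
Suppose that $\omega_-$ is generic, and that
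\begin{enumerate}
\item $\omega_+=\omega_-+s\,c_1^G(Z)$ for some $s>0$;
\item $G$ acts freely on the $\omega_+$-semistable locus;
\item every component of $M_-^S$ of weight at most zero is contained in $M_+$.
\end{enumerate}
Then $\Omega^{M_+}$ and $\sk_+$ are defined over $\cA_-[[x]]$. There is a unique series $K(\zeta)$ over this ring with $K\sk_+=\sk_-$, and it is a morphism of CohFTs $\Omega^{M_+}\to\Omega^{M_-}$.
\end{theorem}

\begin{proof}
Let $F$ be the union of the components in (c), and $F'$ the rest of $M_-^S$. Since $F$ is proper and lies in the open substack $M_+\cap M_-$, it is also a union of components of $M_+^S$. By localization and Kirwan surjectivity \cite{kirwan}, some $\alpha_0\in H_{G\times S}(Z)$ restricts to a power $\varphi^j$ on $F$ and to zero on $F'$. We add $x_0\alpha_0$ to $\alpha$, and set $x_0=0$ at the end.

\emph{Step 1: Definition of $K$.} In a homogeneous element of $\cA_+$ of degree $m$, the powers of $\varphi$ are non-negative. So each monomial has $(c_1^G(Z),d)\le m$, and hence $\omega_-(d)\ge\omega_+(d)-sm$. Therefore
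\begin{equation}\label{graded}
\text{homogeneous elements of $\cA_+$ lie in $\cA_-$.}
\end{equation}
This applies to the coefficients of $\Omega^{M_+}$ and $\sk_+$, for each monomial in $x,\zeta$.

By (b), $M_+$ has no twisted sectors. Choose homogeneous classes $\beta_i$ whose classical Kirwan images form a basis of $\cH(M_+)$. The $\sk_+(\beta_i)$ then form a basis over $\cA_+[[x,\zeta]]$. The change of basis and its inverse are homogeneous, so they are also defined over $\cA_-[[x,\zeta]]$. Define $K$ by $K\sk_+(\beta_i)=\sk_-(\beta_i)$.

\emph{Step 2: The common components.} By locality, $I_+|_F=I_-|_F$. By Theorem \ref{woodward}, Proposition \ref{loc} therefore assigns to $F$ the same background on both sides. Thus $\Omega^F$ and $L_F$ are the same on both sides, and are defined over $R=(\cB_+\cap\cB_-)[[x]]$. Moreover
\begin{equation}\label{common}
\pi_F^+\sk_+(\beta)=L_F^{-1}\partial_\beta I_\pm|_F=\pi_F^-\sk_-(\beta)
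\end{equation}
is defined over $R$. Taking $\beta=\beta_i$ and using Step 1, we see that $\pi_F^+$ is defined over $R$ and that
$$\pi_F^-K=\pi_F^+.$$
By Lemma \ref{criterion} (b), $\pi_F^+$ is a morphism over $R$, and hence over $\cB_-[[x]]$.

Proposition \ref{inj} implies, on taking lowest terms in $\zeta$, that $\pi_F^-$ is injective on $\cH(M_-)\otimes\cA_-[[x,\zeta]]$. So \eqref{common} gives $K\sk_+(\beta)=\sk_-(\beta)$ for every $\beta$.

\emph{Step 3: The pairings.} Let $\partial=\partial/\partial x_0$, and let $A_\pm,A_F,A_{F'}$ be the operators of Proposition \ref{standard} (d). Call a series $T$ between two of these state spaces \emph{flat} if
$$\zeta\partial T=TA_{\rm source}-A_{\rm target}T.$$
Flatness is preserved by composition and by $\dagger$. The localization maps are flat by their definition; for $\pi_F^+$ the equation holds over $R$, by \eqref{graded}. Hence $\pi_F^-$ kills $\zeta\partial K-KA_++A_-K$, and $K$ is flat by injectivity.

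Thus $T=\pi_{F'}^-K(\pi_F^+)^\dagger$ is flat. Suppose that it has a lowest non-zero coefficient $T_0$ in $\zeta$. Then $T_0A_F=A_{F'}T_0$. By the choice of $\alpha_0$, both $A_F-\varphi^j$ and $A_{F'}$ are small. So $T_0=A_{F'}^mT_0A_F^{-m}$ tends to zero as $m\to\infty$, a contradiction. Therefore $T=0$.

We also have $\pi_F^-K(\pi_F^+)^\dagger=\pi_F^+(\pi_F^+)^\dagger=1$. Since $(\pi_F^-,\pi_{F'}^-)$ is unitary, these two equations give $K(\pi_F^+)^\dagger=(\pi_F^-)^\dagger$. Taking adjoints, we find $\pi_F^-KK^\dagger=\pi_F^-$. By injectivity, $KK^\dagger=1$.

\emph{Step 4: All genera.} Lemma \ref{cancel} now applies to $K$ and $\pi_F^-$, with the rings $\cA_-[[x]]\subset\cB_-[[x]]$.
\end{proof}

\section{The quantum Kirwan morphism}

We return to the notation of the introduction, and construct a variety to which Theorem \ref{compare} applies. We use Reichstein's theorem \cite[Theorem 2.1]{reichstein} several times. It concerns an equivariant morphism of projective varieties, whose source is polarized by a large multiple of the polarization of the target plus a relatively ample class. It states that preimages of stable points are stable and preimages of unstable points are unstable.

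\subsection{Compactification of the homotopy quotient}

The following notion comes from Dolgachev-Hu \cite{dh}.

\begin{definition}\label{abundant} {\rm (Abundant actions)}
An action on a projective variety is \emph{abundant} if, whenever a non-trivial one-parameter subgroup fixes a point, it has non-zero weight there on some linearized line bundle.
\end{definition}

Torus actions are abundant. For an abundant action, a polarization outside a finite union of hyperplanes has no strictly semistable points. Indeed, otherwise some semistable point has infinite stabilizer in a fixed maximal torus, and this stabilizer has weight zero on the polarization. There are only finitely many such stabilizers, and finitely many components of their fixed loci.

\begin{lemma}\label{models}
\begin{enumerate}
\item {\rm (Extension of the group)} There is a smooth projective $G'$-variety $X'$ that contains $X\times_GG'$ as the complement of a nef effective invariant divisor. For each regular polarization of $X$, the set $X^{\sss}\times_GG'$ is the semistable locus of a polarization of $X'$. The restriction $H_{G'}(X')\to H_G(X)$ is surjective.
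\item {\rm (Abundance)} There is a sequence $\tilde X\to X'$ of blow-ups along smooth invariant centers, lying over points with infinite stabilizer, such that $\tilde X$ is abundant.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Only finitely many semistable loci occur \cite{dh}. Represent the regular ones by polarizations $L_1,\ldots,L_m$. The variety $G'/G$ is affine. Let $Q$ be its projective closure for an equivariant closed embedding in a representation. A power of $L_i$ embeds $X\times_GG'$ equivariantly in $\P(W_i)\times G'/G$, for some representation $W_i$. Let $X'$ be an equivariant resolution of its closure in $\prod\P(W_i)\times Q$. The required divisor $B'$ is the pull-back of the hyperplane at infinity of $Q$.

Polarize $X'$ by $\cO_{\P(W_i)}(1)$ plus a small ample class plus a large multiple of $B'$. The points at infinity of $Q$ are unstable, so $B'$ is unstable by Reichstein's theorem. Invariant sections on $X'$ restrict to invariant sections on $X$. Conversely, any finite set of invariant sections on $X$ extends once the multiple of $B'$ is large. So the semistable locus is $X^{\sss}\times_GG'$.

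The Hodge structure on $H_G(X)$ is pure. In any given degree, $H_{G'}(X')$ is the cohomology of an $X'$-bundle over a product of Grassmannians. Surjectivity therefore follows from \cite[Corollaire 3.2.17]{deligne}.

(b) Take an equivariant log resolution of the closed set of points with infinite stabilizer, with preimage $\bigcup E_i$. Suppose that a non-trivial one-parameter subgroup fixes a point, and has weight zero there on each $\cO(E_i)$. Its fixed locus is then transverse to the $E_i$ through this point. So it contains a point with finite stabilizer, which is impossible.
\end{proof}

If $G=G'$ we take $X'=X$, and if $X'$ is abundant we take $\tilde X=X'$. Put
$$G_0=G'\times\C^\times,\qquad \hat G=G_0\times\C^\times.$$
Let $\chi_0,\chi_1$ be the basic characters of the two new factors, and put $\theta=\det+\chi_0$ in additive notation. Embed $G$ in $\hat G$ by $g\mapsto(g,\det g^{-1},1)$. Then $V$ extends to $\hat G$, with
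$$V_0=\Hom(\C^N,\C^r\oplus\C_{\chi_0}),\qquad V_1=\Hom(\C^N,\C_{\chi_1}).$$

\begin{definition} {\rm (The compactification)}
Let $\hat G$ act on $X'\times\P^1$, with weight $\chi_1$ at $0\in\P^1$. Blow up the centers of Lemma \ref{models} (b) inside the successive strict transforms of $X'\times\{0\}$, and call the result $X_1$. It contains $\tilde X$ as a divisor. The last factor of $\hat G$ fixes this divisor and acts with weight one on its normal bundle $\cL$. Take a second line $\P^1$, whose coordinate $p$ has weight $-\theta$, and put
$$\XX=X_1\times\P^1,\qquad X_N=(\XX\times V^\circ)/\hat G,\qquad Z=\XX\times\P(V_0\oplus\C)\times\P(V_1\oplus\C).$$
The group $S$ acts through $V$. The two hyperplanes at infinity are denoted $D_0,D_1$.
\end{definition}

The variety $X_N$ is an $\XX$-bundle over a product of Grassmannians. Since $\XX$ contains
$$(X\times_GG')\times\C^\times\times\C^\times=X\times_G\hat G$$
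as an open subset, $X_N$ compactifies $X\times_GV^\circ$. If $\tilde X=X$, then $X_N$ is an $X$-bundle over $(\P^1\times\P^1\times V^\circ)/\hat G$.

\subsection{Two polarizations}

For a cocharacter $\xi$ of a product of general linear groups, let $|\xi|$ be the largest absolute value of its exponents. Let $\mu_\eta(y,\xi)$ be the weight of $\xi$ on a class $\eta$ at the point $\lim_{t\to0}\xi(t)y$. By the Hilbert-Mumford criterion, $y$ is semistable if and only if these weights are non-negative. On each maximal torus $\mu_\eta(y,\cdot)$ is Lipschitz, uniformly in $y$ and in $\eta$ from a bounded set of polarizations.

\begin{lemma}\label{hm} {\rm (Semistability)}
Let $\eta$ range over a bounded set of polarizations of $\XX$. There is a constant $a$, independent of $N$, such that the following hold on $Z$ for $\eta+a_0D_0+a_1D_1$ with $a_0,a_1\ge a$.
\begin{enumerate}
\item The divisors $D_0,D_1$ are unstable. A point $(y,v)\in\XX\times V$ is semistable if and only if $\mu_\eta(y,\xi)\ge0$ for all $\xi$ such that $\xi(t)v$ has a limit in $V$.
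\item If $\eta=\eta'+c(\theta+\chi_1)$ and $|\mu_{\eta'}(\cdot,\xi)|<c|\xi|$ for all $\xi\ne0$, then the semistable locus is $\XX\times V^\circ$.
\end{enumerate}
The same statements hold for $G_0$, $V_0$, $\theta$ and any projective $G_0$-variety in place of $\hat G$, $V$, $\theta+\chi_1$ and $\XX$.
\end{lemma}

\begin{proof}
Take $a$ larger than the Lipschitz constant. The central cocharacter that scales $V_i$ destabilizes $D_i$. For $v\in V$, the weight $\mu_{D_0+D_1}(v,\xi)$ vanishes on the cone of those $\xi$ for which the limit exists. In general it is at least the distance from $\xi$ to this cone. This proves (a).

If $v\in V^\circ$, the limit exists only when all exponents of $\xi$ are non-negative, and then $(\theta+\chi_1,\xi)\ge|\xi|$. If $v\notin V^\circ$, then $v$ is fixed by a cocharacter with one exponent $-1$ and the others zero. This proves (b).
\end{proof}

\begin{proposition}\label{twopol} {\rm (Existence of the polarizations)}
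There is a weight $k$ with the following property. For all large $N$ and each regular polarization of $X$, the $\hat G$-variety $Z$ has polarizations $\omega_\pm$ satisfying the hypotheses of Theorem \ref{compare}, with $M_+=X_N$. The locus $v=0$ in $M_-$ is $(X^{\sss}\times_G\hat G)/\hat G=Y$, and it is a fixed component with normal bundle $V$.
\end{proposition}

\begin{proof}
There are finitely many semistable loci, so it suffices to treat one, provided that $k$ does not depend on it. Start with the polarization of $X'$ from Lemma \ref{models}. Add the class of a fiber over $\P^1$ and subtract suitable small multiples of the exceptional divisors. This gives a polarization $\omega_1$ of $X_1$ whose restriction to $\tilde X$ has semistable locus $X^{\sss}\times_GG'$. We normalize it so that the last factor of $\hat G$ has weight zero along $\tilde X$. Choose $C$ with $|\mu_{\omega_1}(\cdot,\xi)|<C|\xi|$ for $\xi\neq0$. Put
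$$\eta=\omega_1+4C\,[p=\infty]-c\,\theta,\qquad \omega_-=\eta+\epsilon\chi_1+a(D_0+D_1).$$
Here $c$ is close to $2C$, the constant $a$ is large, and $0<\epsilon<1$ is small and is chosen after $N$.

\emph{Step 1: The quotient $M_+$.} Choose $C_1$ such that the weights of all classes near $\eta+\epsilon\chi_1$, for $0\le\epsilon\le1$, are bounded in absolute value by $C_1|\xi|$. We have
$$c_1^{\hat G}(Z)=c_1^{\hat G}(\XX)+\sum_i(\dim V_i+1)D_i+N(\theta+\chi_1).$$
Take $s=2C_1/N$ and $\omega_+=\omega_-+s\,c_1^{\hat G}(Z)$. For large $N$ the term $s\,c_1^{\hat G}(\XX)$ is a small perturbation. So $\omega_+$ is ample, and by Lemma \ref{hm} (b) its semistable locus is $\XX\times V^\circ$. The action there is free, with quotient $X_N$.

\emph{Step 2: An intermediate quotient.} Consider the $G_0$-variety
$$Z_0=\tilde X\times\P^1\times\P(V_0\oplus\C),$$
polarized by $\eta+aD_0$. It is abundant. All linearized divisor classes on $\tilde X$ extend to $X_1$. So after perturbing $\omega_1$ and $c$ we may assume that $Z_0$ has no strictly semistable points. Let $M_0=Z_0\qu G_0$. With $u=(\theta,\xi)$, we have
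$$\mu_\eta((y,p),\xi)=\mu_{\omega_1}(y,\xi)+
\begin{cases}-cu,&p=0,\\ (4C-c)u,&p=\infty,\\ \max(-cu,(4C-c)u),&\text{otherwise.}\end{cases}$$
We apply Lemma \ref{hm} to a point $(y,p,v_0)$. The scalar cocharacter destabilizes $p=0$. If $p=\infty$, the point is semistable exactly when $v_0$ is surjective onto each block. If $v_0=0$, the point is semistable exactly when $p\ne0,\infty$ and $y\in\tilde X^{\sss}$, because every cocharacter of $G'$ lifts to $\ker\theta$. Thus the locus $v_0=0$ in $M_0$ is $Y$.

Suppose that $(y,p,v_0)$ represents an $S$-fixed point of $M_0$. There is a unique rational cocharacter $\sigma$ of $G_0$ such that the cocharacter $(\sigma,1)$ of $G_0\times S$ fixes it. After conjugation $\sigma$ is diagonal. It is then the unique solution of the following linear conditions: it fixes $(y,p)$, and it has exponent $-1$ on each non-zero row of $v_0$. There are finitely many such systems, and they do not depend on $N$ or on the polarization. Hence $\sigma$ is bounded, and so is the weight $\lambda$ of $\cL$ at the point. The sum of the tangent weights of $M_0$ is
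$$N\big(r+1+(\theta,\sigma)\big)+O(1),$$
where $O(1)$ is bounded independently of $N$. If $p=\infty$, all exponents of $\sigma$ are $-1$, and the sum is $O(1)$. Otherwise $(\theta,\sigma)=0$, and the sum is $N(r+1)+O(1)$. Fix a positive integer $k$ larger than all possible values of $\lambda$.

\emph{Step 3: The quotient $M_-$.} The locus $Z_0\times\{v_1=0\}$ is the source of the action of the last factor of $\hat G$ on $Z$. Its normal bundle $\cL\oplus V_1$ has weight one, and $\omega_-$ has weight $\epsilon$ there. For small $\epsilon$, the quotient of $Z$ by this factor is therefore $\P(\cL\oplus V_1)\to Z_0$, polarized by $\eta+aD_0+\epsilon\,\cO(1)$; see \cite{thaddeus}. By Reichstein's theorem, $\omega_-$ is regular for small $\epsilon$, and
$$M_-=\P(\cL\oplus V_1)\longrightarrow M_0.$$
The locus $v=0$ is the section $\P(\cL)$ over $Y$, as claimed.

Over a fixed point of $M_0$, the fixed loci are $\P(\cL)$ and $\P(V_1)$. The fiber directions add $N(k-\lambda)$ to the weight at the first and $\lambda-k$ at the second. By Step 2, for large $N$ every fixed point of weight at most zero lies in $\P(V_1)$ and has $p=\infty$. At such a point $v\in V^\circ$, so the point belongs to $M_+$. Finally, a small perturbation makes $\omega_-$ generic without changing either quotient.
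\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{models} (a), each class $\beta\in H_G(X)$ lifts to $X'$. We denote the pull-back of a lift to $Z$ by $\hat\beta$. Write $\alpha=\sum x_i\alpha_i$ and $\hat\alpha=\sum x_i\hat\alpha_i$. Apply Theorem \ref{compare} to $\hat\alpha$ and the polarizations of Proposition \ref{twopol}. Let $K$ be the composition of the resulting morphism with the localization morphism $\pi_Y^-$. Then $K$ is a morphism $\Omega^{X_N,\bt_N}\to\Omega^{Y,V,\bt_Y}$ over $\cB_-[[x]]$, where
\begin{equation}\label{data}
\bt_N=\kappa_+(\hat\alpha),\qquad \bt_Y=[I_-(\hat\alpha)|_Y]_+-\zeta,\qquad K\sk_+(\beta)=L_Y^{-1}\partial_\beta I_-(\hat\alpha)|_Y
\end{equation}
for all $\beta\in H_{\hat G\times S}(Z)$. This proves (a).

Let $B$ be the sum of $D_0$, $D_1$, the pull-back of $B'$, and the pull-backs of the points $0,\infty$ of both lines. It is a nef effective invariant divisor on $Z$, and
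$$(Z-B)/\hat G=(X\times V)/G.$$
Linearized line bundles on $Z-B$ extend to $Z$, so $N_1^G(X)$ is a subspace of $N_1^{\hat G}(Z)$. The divisor $B$ has degree zero on this subspace.

Consider a gauged map of degree $d$ contributing to $I_-|_Y$. Its principal component is not contained in $B$, and $B$ is nef on its bubbles. Hence $(B,d)\ge0$. If equality holds, the principal component misses $B$, and then by connectedness so does every bubble. On the series in question, keeping the terms with $d\in N_1^G(X)$ is therefore the same as keeping those with $(B,d)=0$. This operation is a ring homomorphism, and it replaces $I_-|_Y$ by the restriction to $Y$ of the potential of $(X\times V)/G$. By $S$-localization, the latter is the potential $I_X(\alpha)$ of $X/G$, twisted by the inverse Euler class of the index of $V$.

It remains to let $\varphi\to\infty$. As representations of $G$, both $\det V_0$ and $V_1$ are trivial. Consider a family of $G$-bundles on twisted curves of genus $g$, such that $V$ has ages $a_i$ at the markings. Orbifold Riemann-Roch gives
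\begin{equation}\label{euler}
\Eul(\operatorname{Ind}V)^{-1}=e_V^{g-1}\,\varphi^{\sum a_i}\,\big(1+O(\varphi^{-1})\big).
\end{equation}
In the same way, the twisted pairing of $\varphi^{-\age}\gamma$ with $\varphi^{-\age}\gamma'$ equals $e_V^{-1}((\gamma,\gamma')+O(\varphi^{-1}))$. Pairing the twisted potential with $\varphi^{-\age}\gamma$, we obtain
$$\spe\big(\varphi^{\age}I_-(\hat\alpha)|_Y\big)=I_X(\alpha).$$
The coefficients are homogeneous rational functions of $\zeta$ and $\varphi$, so their expansions at $\varphi=\infty$ and at $\zeta=0$ agree. Taking non-negative parts and using Theorem \ref{woodward} for $X$ gives $\spe(\varphi^{\age}\bt_Y)=\kappa_X^G(\alpha)$.

Now apply \eqref{euler} to stable maps to $Y$. It shows that $\varphi^{\age}L_Y\varphi^{-\age}$ specializes to the operator $L$ of the untwisted theory with background $\kappa_X^G(\alpha)$. With \eqref{data} this gives
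\begin{equation}\label{linear}
\spe\big(\varphi^{\age}K\sk_+(\hat\beta)\big)=[L^{-1}D_\alpha\kappa_X^G(\beta)]_+,\qquad\beta\in H_G(X),
\end{equation}
which completes (b). It also shows that
$$\spe\Big(e_V^{1-g}\,\Omega^{Y,V,\bt_Y}_{g,n}(\varphi^{-\age}\gamma_1,\ldots,\varphi^{-\age}\gamma_n)\Big)=\Omega^{Y,\kappa_X^G(\alpha)}_{g,n}(\gamma_1,\ldots,\gamma_n).$$
Part (c) follows from this equation, part (a), and Lemma \ref{criterion} (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{agv} D. Abramovich, T. Graber, and A. Vistoli. Gromov-Witten theory of Deligne-Mumford stacks. \emph{Amer. J. Math.} 130, 2008.

\bibitem{bgr} S. Bosch, U. G\"untzer, and R. Remmert. \emph{Non-Archimedean analysis}. Springer, 1984.

\bibitem{cfk} I. Ciocan-Fontanine and B. Kim. Higher genus quasimap wall-crossing for semi-positive targets. arXiv:1308.6377.

\bibitem{cgt} T. Coates, A. Givental, and H.-H. Tseng. Virasoro constraints for toric bundles. \emph{Forum Math. Pi} 12, e4, 2024.

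\bibitem{deligne} P. Deligne. Th\'eorie de Hodge II. \emph{Publ. Math. IH\'ES} 40, 1971.

\bibitem{dh} I. Dolgachev and Y. Hu. Variation of geometric invariant theory quotients. \emph{Publ. Math. IH\'ES} 87, 1998.

\bibitem{fan} H. Fan. Chern classes and Gromov-Witten theory of projective bundles. \emph{Amer. J. Math.} 143, 2021.

\bibitem{fanlee} H. Fan and Y.-P. Lee. On Gromov-Witten theory of projective bundles. \emph{Michigan Math. J.} 69, 2020.

\bibitem{givental} A. Givental. Gromov-Witten invariants and quantization of quadratic Hamiltonians. \emph{Mosc. Math. J.} 1, 2001.

\bibitem{cone} A. Givental. Symplectic geometry of Frobenius structures. In \emph{Frobenius manifolds}, Vieweg, 2004.

\bibitem{gonzalez} E. Gonz\'alez. Quantum Kirwan and shift operators. arXiv:2612.20245.

\bibitem{gsw} E. Gonz\'alez, P. Solis, and C. Woodward. Properness for scaled gauged maps. \emph{J. Algebra} 490, 2017.

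\bibitem{gp} T. Graber and R. Pandharipande. Localization of virtual classes. \emph{Invent. Math.} 135, 1999.

\bibitem{gyy} Z. Gu, S. Yu, and T. Y. Yu. Quantum cohomology of variations of GIT quotients and flips. arXiv:2508.15770.

\bibitem{toric} H. Iritani. Global mirrors and discrepant transformations for toric Deligne-Mumford stacks. arXiv:1906.00801.

\bibitem{blowup} H. Iritani. Quantum cohomology of blowups. arXiv:2307.13555.

\bibitem{fourier} H. Iritani. Fourier analysis of equivariant quantum cohomology. arXiv:2501.18849.

\bibitem{kirwan} F. Kirwan. \emph{Cohomology of quotients in symplectic and algebraic geometry}. Princeton University Press, 1984.

\bibitem{km} M. Kontsevich and Yu. Manin. Relations between the correlators of the topological sigma-model coupled to gravity. \emph{Comm. Math. Phys.} 196, 1998.

\bibitem{lmp} F. Lalonde, D. McDuff, and L. Polterovich. Topological rigidity of Hamiltonian loops and quantum homology. \emph{Invent. Math.} 135, 1999.

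\bibitem{mcduff} D. McDuff. Hamiltonian $S^1$-manifolds are uniruled. \emph{Duke Math. J.} 146, 2009.

\bibitem{openai} OpenAI. Virasoro constraints under projectivization. Preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{ppz} R. Pandharipande, A. Pixton, and D. Zvonkine. Relations on $\Mbar_{g,n}$ via $3$-spin structures. \emph{J. Amer. Math. Soc.} 28, 2015.

\bibitem{pt} D. Pomerleano and C. Teleman. Quantization commutes with reduction again: the quantum GIT conjecture I. arXiv:2405.20301.

\bibitem{reichstein} Z. Reichstein. Stability and equivariant maps. \emph{Invent. Math.} 96, 1989.

\bibitem{seidel} P. Seidel. $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings. \emph{Geom. Funct. Anal.} 7, 1997.

\bibitem{thaddeus} M. Thaddeus. Geometric invariant theory and flips. \emph{J. Amer. Math. Soc.} 9, 1996.

\bibitem{totaro} B. Totaro. The Chow ring of a classifying space. In \emph{Algebraic $K$-theory}, Proc. Sympos. Pure Math. 67, 1999.

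\bibitem{tseng} H.-H. Tseng. Orbifold quantum Riemann-Roch, Lefschetz and Serre. \emph{Geom. Topol.} 14, 2010.

\bibitem{qk1} C. Woodward. Quantum Kirwan morphism and Gromov-Witten invariants of quotients I. \emph{Transform. Groups} 20, 2015. Corrected version, arXiv:1204.1765.

\bibitem{qk3} C. Woodward. Quantum Kirwan morphism and Gromov-Witten invariants of quotients III. \emph{Transform. Groups} 20, 2015. Corrected version, arXiv:1408.5869.

\bibitem{zhou} Y. Zhou. Quasimap wall-crossing for GIT quotients. arXiv:1911.02745.

\bibitem{zong} Z. Zong. Equivariant Gromov-Witten theory of GKM orbifolds. arXiv:1604.07270.

\end{thebibliography}

\end{document}
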